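\documentclass[12pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\K}{\mathbb K}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fD}{\mathfrak D}
\newcommand{\Om}{\overline\Omega}
\newcommand{\db}{\bar d}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Lie}{\operatorname{Lie}}
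\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\xc}[1]{\par\medskip\noindent{\em #1}\ }

\title[Growth of Lie algebras of vector fields]{Rigidity of growth for Lie algebras of vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a finitely generated Lie algebra of analytic or formal vector fields in $n$ variables or, more generally, a finitely generated Lie algebra of derivations of rank $n$ of a domain of characteristic zero. We prove that the growth of $L$ is either polynomially bounded or of type $\exp(t^{r/(r+1)})$ for an integer $1\le r\le n$, and that every such $r$ occurs. In particular, growth slower than $\exp(\sqrt t)$ is polynomial: the analogue of Grigorchuk's gap conjecture holds for vector fields, although it fails for abstract Lie algebras. We also prove an analogue of Gromov's theorem, which characterizes polynomial growth and shows that it forces $L$, modulo a solvable ideal, to be a Lie algebra of regular vector fields on an affine variety. For primitive $L$, the integer $r$ is the differential type of the field of coefficients. The same list of growth rates holds for finitely generated modules of functions and tensor fields, and hence for the observation spaces of analytic control systems. The proofs rest on a dichotomy: after scalars are extended to the functions of small differential type, either a power of an ideal of finite codimension annihilates the module, or Pl\"unnecke's inequality forces its subspaces to expand.
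\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $A$ be a commutative domain over a field $\K$ of characteristic zero, with fraction field $Q$. The {\em rank} of a Lie subalgebra $L\subseteq\Der_\K(A)$ is the dimension of its $Q$-linear span $QL$ in $\Der_\K(Q)$. We call $L$ a {\em Lie algebra of vector fields} if its rank is finite. This covers derivations of affine domains, formal vector fields in finitely many variables and, by passing to germs at a point, real analytic, holomorphic or meromorphic vector fields on a connected manifold. If $L$ is generated by $s_1,\ldots,s_m$, let $L_t$ be the span of their brackets of length at most $t$, and put
$$
\gamma_L(t):=\dim_\K L_t .
$$
We say that $L$ has {\em polynomial growth} if $\gamma_L$ is bounded by a polynomial.

Belabbas recently proved that a finitely generated Lie algebra consisting of locally finite derivations of an affine algebra is finite-dimensional~\cite{Belabbas}. This is a criterion for $\gamma_L$ to be bounded, within a class where the growth is always polynomial: a bracket of length $t$ sends the generators of an affine algebra to polynomials of degree $O(t)$. For analytic vector fields much faster growth is possible. Kirillov and Kontsevich found in 1983 that two generic vector fields on the line generate a Lie algebra of intermediate growth~\cite{KK,KKM}. Formulas of Molev give the rate $\exp(t^{n/(n+1)+o(1)})$ for $n+1$ or more generic vector fields in dimension $n$~\cite{Molev}; see~\cite[\S2.3]{Petrogradsky2020}.

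Two questions arise. The first is which rates occur between the algebraic and the generic case. For groups, Grigorchuk's gap conjecture predicts that nothing lies between polynomial growth and $\exp(\sqrt t)$~\cite{Grigorchuk}. For abstract Lie algebras there is no such gap: every rate $\exp(t^\alpha)$ with $0<\alpha<1$ occurs, even among simple Lie algebras~\cite{Greenfeld2020}. The second question is whether polynomial growth forces an algebraic origin, in the way that it forces a group to be virtually nilpotent~\cite{Gromov}.

Neither question is settled by measuring how transcendental the coefficients are. Suppose that $f(x)$ satisfies no algebraic differential equation. Then $\Lie(\partial_x,f\partial_y)$ is spanned by $\partial_x$ and the $f^{(j)}\partial_y$, and grows linearly. On the other hand, $\Lie(\partial_x,\partial_y,fy\partial_y)$ contains $P\partial_y$ for every polynomial $P$ in the derivatives of $f$, and grows like the partition function. In the first example the transcendence is confined to a nilpotent ideal. We show that nilpotence is the only mechanism by which transcendence can fail to produce growth, and this answers both questions.

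\subsection*{Main results}

\begin{introtheorem}[Growth of Lie algebras of vector fields]\label{thm:main}
Let $L$ be a finitely generated Lie algebra of vector fields of rank $n$ over a field of characteristic zero. Then either $L$ has polynomial growth, or there are an integer $r$ with $1\le r\le n$ and constants $c,C>0$ such that
$$
\exp\bigl(c\,t^{r/(r+1)}\bigr)\le\gamma_L(t)\le\exp\bigl(C\,t^{r/(r+1)}\bigr)\qquad\text{for all large }t.
$$
\end{introtheorem}

We write $r(L)$ for this integer, and set $r(L):=0$ in the case of polynomial growth. No genericity or transitivity is assumed. Every value $1\le r\le n$ is attained by holomorphic vector fields on $\C^n$ (Example~\ref{ex:all}).

Theorem~\ref{thm:main} is a special case of a statement about modules. Let $L$ be any finitely generated Lie algebra. An {\em $L$-field} is a field $Q\supseteq\K$ on which $L$ acts by $\K$-derivations whose $Q$-linear span is finite-dimensional; the dimension of this span is the {\em rank} of $Q$. An {\em $L$-space over $Q$} is a $Q$-vector space $E$ with an $L$-module structure such that
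$$
X(ae)=X(a)e+aX(e)\qquad(X\in L,\ a\in Q,\ e\in E).
$$
Meromorphic functions, vector fields and tensor fields form finite-dimensional $L$-spaces. We denote by $\fD(E)$ the $Q$-linear span of the image of $L$ in $\Der_\K(Q)\oplus\End_\K(E)$, and call $\dim_Q\fD(E)$ the {\em rank} of $E$. Finally, $U$ is the enveloping algebra of $L$, and $U_t$ is the span of the products of at most $t$ generators.

\begin{introtheorem}[Growth of modules]\label{thm:modules}
Let $E$ be a finite-dimensional $L$-space over an $L$-field of rank $n$, and let $M_0\subseteq E$ be a finite-dimensional $\K$-subspace. Then either $\dim_\K U_tM_0$ is bounded by a polynomial, or
$$
\log\dim_\K U_tM_0\asymp t^{r/(r+1)}\qquad\text{for an integer }1\le r\le n.
$$
\end{introtheorem}

The proof also identifies the cause of polynomial growth. Call an $L$-module {\em algebraic} if it embeds in an $L$-space of finite rank over an $L$-field that is finitely generated over $\K$. Thus the action on an algebraic module factors through a Lie algebroid on an algebraic variety.

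\begin{introtheorem}[Polynomial growth is algebraic]\label{thm:gromov}
For a finitely generated Lie algebra of vector fields $L$, the following conditions are equivalent:
\begin{enumerate}
\item $L$ has polynomial growth;
\item $\liminf_{t\to\infty}t^{-1/2}\log(1+\gamma_L(t))=0$;
\item there is a chain of ideals $0=I_0\subseteq\cdots\subseteq I_c=L$ whose quotients $I_j/I_{j-1}$ are algebraic $L$-modules.
\end{enumerate}
In that case $L$ has an ideal $J$ such that $[J,L]$ is nilpotent and $L/J$ embeds in $\Der_\K(B)$ for an affine domain $B$. In particular, if $L$ has no nonzero abelian ideal, then $L$ has polynomial growth if and only if it embeds in $\Der_\K(B)$ for an affine domain $B$.
\end{introtheorem}

These results do not determine the finer behavior of $\gamma_L$ in the polynomial case. We do not know whether the degree of growth is always an integer. For abstract Lie algebras, every increasing polynomially bounded function occurs up to equivalence~\cite{Greenfeld2026}.

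\subsection*{Consequences of the main results}

The integer $r(L)$ can often be read off from the vector fields. Choose a basis $X_1,\ldots,X_n\in L$ of $QL$. The {\em coefficient field} $C(L)\subseteq Q$ is generated over $\K$ by the coordinates of all elements of $L$ in this basis. It does not depend on the basis, and it is stable under $L$. The {\em type} $\tau(L)$ is the least integer $r\ge0$ such that $\trdeg_\K\K(U_ta)=O(t^r)$ for every $a\in C(L)$. When $L$ contains the coordinate vector fields, $\tau(L)$ is the differential type, in the sense of Kolchin~\cite{Kolchin}, of the coefficients of the generators. We call $L$ {\em primitive} if it preserves no foliation in the following sense: for an algebraic closure $\overline Q$ of $Q$, the only $\overline Q$-subspaces of $\overline QL$ that are closed under brackets and normalized by $L$ are $0$ and $\overline QL$.

\begin{introtheorem}[The exponent of a primitive Lie algebra]\label{thm:primitive}
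Let $L$ be a finitely generated Lie algebra of vector fields. Then $r(L)\le\tau(L)$, with equality if $L$ is primitive.
\end{introtheorem}

Every Lie algebra of rank one is primitive. Hence, for meromorphic functions $f_1,\ldots,f_k$ of one variable, $\Lie(\partial,f_1\partial,\ldots,f_k\partial)$ has polynomial growth if each $f_j$ satisfies an algebraic differential equation, and has growth of type $\exp(\sqrt t)$ otherwise. By H\"older's theorem on the gamma function, $\Lie(\partial,\Gamma\partial)$ is of the second kind.

The next result shows that, for generators of the kind considered in~\cite{Belabbas}, the coefficients are automatically those of an algebraic variety.

\begin{introtheorem}[Locally finite generators]\label{thm:lf}
Let $L$ be a Lie algebra of vector fields generated by finitely many elements whose adjoint actions on $L$ are locally finite. Then $C(L)$ is a finitely generated field, $L$ has polynomial growth, and the quotient of $L$ by a central ideal embeds in $\Der_\K(B)$ for an affine domain $B$.
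\end{introtheorem}

Theorem~\ref{thm:main} also applies to abstract Lie algebras having a subalgebra of finite codimension that contains no nonzero ideal, and to the relatively free algebras of any variety generated by a Lie algebra of vector fields (Corollaries~\ref{cor:codim} and~\ref{cor:varieties}).

\subsection*{Outline of the proof of Theorem~\ref{thm:modules}}

Fix an integer $\rho\ge1$. The functions $a\in Q$ with $\trdeg_\K\K(U_ta)=O(t^{\rho-1})$ form an $L$-stable subfield $F$, which we use as a field of scalars. Call $e\in E$ {\em thin} if it is annihilated by a power of an ideal $\fn\subseteq F\otimes L$ that has finite codimension and acts trivially on $F$. We prove that
\begin{equation}\label{eq:roadmap}
\begin{aligned}
e\text{ thin}&\ \Longrightarrow\ \log\dim U_te=O\bigl(t^{(\rho-1)/\rho}+\log t\bigr),\\
e\text{ not thin}&\ \Longrightarrow\ \log\dim U_te\ge c\,t^{\rho/(\rho+1)}.
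\end{aligned}
\end{equation}
The upper bound for $\rho=r+1$ matches the lower bound for $\rho=r$, and the theorem follows.

The first implication comes down to counting differential monomials. For the second, choose $\fn$ whose span in $\fD(E)$ is as small as possible. Minimality forces the elements of $\fn$ of length at most $t$ to depend on about $t^\rho$ independent parameters, in every direction of that span. Pl\"unnecke's inequality then shows that these elements double the dimension of any subspace of dimension below $\exp(ct^\rho)$, provided that the subspace contains no nonzero vector killed by $\fn$. Doubling about $t^\rho$ times, at cost $t$ each time, gives the exponent $\rho/(\rho+1)$. To meet the proviso, we use a first-order differential operator to pass to a subquotient that has no such vectors and still lies in an $L$-space of finite rank.

\subsection*{Related work}

The closest earlier results known to us are those of Kirillov, Kontsevich and Molev cited above, which concern generic vector fields. The rates $\exp(t^{r/(r+1)})$ are also familiar from enveloping algebras of Lie algebras of polynomial growth. They belong to the third level of Petrogradsky's scale~\cite{Petrogradsky1996}, where $r$ may be any positive real number.

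Several of our tools are borrowed. The differential type is due to Kolchin~\cite{Kolchin}, and its description through K\"ahler differentials to Johnson~\cite{Johnson}. Cassidy and Singer separate the part of small type from the rest in their study of differential algebraic groups~\cite{CassidySinger}. The use of an ideal of finite codimension, and of the finite generation that finite codimension provides, follows the strategy of~\cite{Belabbas}. Lemma~\ref{lem:constants} is close to results of Makedonskyi and Petravchuk on nilpotent Lie algebras of derivations~\cite{MP}. Transferring sumset estimates to products of subspaces is an established technique~\cite{BCZ,Lecouvey}, and isoperimetric inequalities for algebras are studied in~\cite{DAdderio}. The use of Gabber's theorem in the proof of Theorem~\ref{thm:lf} is modeled on Fernando's argument~\cite{Fernando}.

\subsection*{A control-theoretic motivation}

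Consider an analytic control system with outputs,
\begin{equation}\label{eq:system}
\dot x=f_0(x)+u_1f_1(x)+\cdots+u_kf_k(x),\qquad y=(h_1(x),\ldots,h_p(x)),
\end{equation}
on a connected manifold of dimension $n$. Let $\mathcal O_t$ be the span of the iterated Lie derivatives of order at most $t$ of the $h_i$ along the $f_j$. Its dimension counts the observables that a linear lift of the system must carry in order to reproduce $t$ derivatives of the output. It is bounded exactly when the system can be immersed in a finite-dimensional bilinear one~\cite{FliessKupka}; for polynomial systems with the state as output, this is the super-linearization characterized in~\cite{Belabbas}. Corollary~\ref{cor:control} describes what happens otherwise: the number of observables is polynomially bounded, or it grows at one of $n$ rates.

\subsection*{Organization of the paper}

Section~\ref{sec:small} constructs the field $F$, and Section~\ref{sec:upper} proves the upper bound. Section~\ref{sec:mainproof} proves Theorems~\ref{thm:main} and~\ref{thm:modules}, taking as given an expansion statement (Proposition~\ref{prop:expansion}), which is established in Section~\ref{sec:expansion}. Section~\ref{sec:consequences} contains the proofs of Theorems~\ref{thm:gromov}, \ref{thm:primitive} and~\ref{thm:lf}, together with the applications.

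\subsection*{Conventions}

The field $\K$ has characteristic zero, and $L$ is a Lie algebra over $\K$ generated by $s_1,\ldots,s_m$. Juxtaposition of sets denotes the span of the products; for instance, $QU_te$ is the $Q$-linear span of $U_te$. A {\em $Q$-submodule} of an $L$-space over $Q$ is an $L$-stable $Q$-subspace, and it is {\em finitely generated} if it equals $QUS$ for a finite set $S$. Tensor products, duals and spaces of linear maps of $L$-spaces carry the usual $L$-actions. We write $f\asymp g$ if $f/g$ lies between two positive constants for all large $t$. Given an integer $\rho\ge1$, a function of $t$ is {\em $\rho$-small} if it is bounded by a polynomial when $\rho=1$, and by $\exp(Ct^{(\rho-1)/\rho})$ for some $C$ when $\rho\ge2$. This class of functions is closed under sums, products and substitutions $t\mapsto Ct$.

\section{Modules of finite rank and functions of small type}\label{sec:small}

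\xc{Preliminary facts.}
Let $Q$ be an $L$-field of rank $n$. The action of $L$ extends uniquely to the algebraic closure of $Q$, with the same rank. An $L$-stable subfield $F\supseteq\K$ of $Q$ is an $L$-field of rank at most $n$, since a $Q$-linear relation among derivations of $F$ can be expanded in an $F$-basis of $Q$.

The span of $L$ in $\Der_\K(Q)$ has a basis of commuting derivations. Indeed, choose $x_1,\ldots,x_n\in Q$ and a basis $\partial_1,\ldots,\partial_n$ with $\partial_ix_j=\delta_{ij}$. Then $[\partial_i,\partial_j]$ belongs to the span and kills every $x_k$, so it is zero.

For an $L$-space $E$, the space $\fD(E)$ is closed under brackets and is itself an $L$-space. If $\dim_QE<\infty$, then $E$ has finite rank, because the elements of $\fD(E)$ that kill $Q$ act $Q$-linearly on $E$. Spaces of finite rank have the usual dimension theory of modules over rings of differential operators.

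\begin{lemma}[Dimension theory]\label{lem:dimension}
Let $E$ be an $L$-space of finite rank $p$ over $Q$, and let $N=QUS$ be a nonzero $Q$-submodule, with $S$ finite.
\begin{enumerate}
\item Every $Q$-submodule $N'\subseteq N$ is finitely generated.
\item One has $\dim_QQU_tS\asymp t^{d(N)}$ for an integer $0\le d(N)\le p$ depending only on $N$. Moreover $d(N)=\max\{d(N'),d(N/N')\}$, where $d(0):=-\infty$.
\item There is an integer $c\ge1$, depending only on $E$, such that $d(QUe)\ge\rho$ implies $\dim_QQU_{ct}e\ge\binom{t+\rho}{\rho}$ for all $t\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the ring of operators on $E$ generated by $Q$ and $\fD(E)$, filtered by the number of factors from $\fD(E)$. Its associated graded ring is a quotient of a polynomial ring in $p$ variables over $Q$. If $L_c$ spans $\fD(E)$, then
$$
QU_tS\subseteq\mathcal D_tS\subseteq QU_{ct}S.
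$$
Thus (1) and (2) are the standard properties of good filtrations and Hilbert polynomials; see~\cite[Chapters~1 and~2]{Bjork}. In (3), the graded module associated with $(\mathcal D_te)_t$ is a quotient of the polynomial ring of Krull dimension at least $\rho$. By Noether normalization it contains a polynomial ring on $\rho$ linear forms, which gives the bound.
\end{proof}

\xc{Functions of small type.}
Fix an integer $\rho\ge1$, and put
$$
F_\rho(Q):=\{a\in Q:\trdeg_\K\K(U_ta)=O(t^{\rho-1})\}.
$$
If $Q'\subseteq Q$ is an $L$-stable subfield, then $F_\rho(Q')=Q'\cap F_\rho(Q)$. The important feature of the next lemma is that its constants do not depend on $\omega$.

\begin{lemma}[Uniform growth of differentials]\label{lem:differentials}
There are an $L$-space $\Om$ over $Q$ and an $L$-equivariant $\K$-derivation $\db:Q\to\Om$ with kernel $F_\rho(Q)$, together with constants $c_0>0$ and $t_0$, such that
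\begin{equation}\label{eq:uniform}
\dim_QQU_t\omega\ge c_0t^\rho\qquad\text{for all }\omega\in\Om\setminus\{0\}\text{ and all }t\ge t_0.
\end{equation}
In particular, $F_\rho(Q)$ is an $L$-stable subfield that is algebraically closed in $Q$. If $\rho>n$, then $F_\rho(Q)=Q$.
\end{lemma}

\begin{proof}
The module of K\"ahler differentials $\Omega:=\Omega_{Q/\K}$ is an $L$-space under the Lie derivative $\mathcal L_Y(a\,db):=Y(a)\,db+a\,d(Yb)$. The $Q$-submodule
$$
\Omega^0:=\{\omega\in\Omega:\omega(X)=0\text{ for all }X\in L\}
$$
has codimension $n$. Since $\mathcal L_{aY}\omega=a\mathcal L_Y\omega+\omega(Y)\,da$, every $Q$-linear relation among elements of $L$ that holds on $Q$ also holds on $\Omega^0$. Hence $\Omega^0$ has rank at most $n$.

Put $P:=\{\omega\in\Omega^0:d(QU\omega)<\rho\}$. By Lemma~\ref{lem:dimension}(1) and~(2), $P$ is a $Q$-submodule, and every nonzero element of $\Omega^0/P$ generates a submodule with $d\ge\rho$. A finite-dimensional $Q$-submodule of $\Omega/P$ therefore meets $\Omega^0/P$ trivially, and has dimension at most $n$. Let $P'/P$ be the largest such submodule. Set $\Om:=\Omega/P'$, and let $\db a$ be the class of $da$.

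The space $\Om$ has no nonzero finite-dimensional $Q$-submodule, and it contains $\Omega^0/P$ with codimension at most $n$. If $\omega\in\Om$ is nonzero, the spaces $QU_t\omega$ increase strictly, so $QU_n\omega$ contains a nonzero element of $\Omega^0/P$. Lemma~\ref{lem:dimension}(3) now gives $\dim_QQU_{n+ct}\omega\ge\binom{t+\rho}{\rho}$, which implies~\eqref{eq:uniform}.

In characteristic zero, $\trdeg_\K\K(U_ta)=\dim_QQU_t\,da$. Thus~\eqref{eq:uniform} shows that $\db$ vanishes on $F_\rho(Q)$. Conversely, suppose that $da\in P'$. Choose a finite set $S\subseteq P'$ that contains $da$ and spans $P'$ modulo $P$. Then $U_1S\subseteq QS+QS'$ for a finite set $S'\subseteq P$, and so $QU_t\,da\subseteq QS+QU_tS'$ has dimension $O(t^{\rho-1})$. Hence $a\in F_\rho(Q)$. Finally, if $\rho>n$, then $P=\Omega^0$ and $\Om=0$.
\end{proof}

Let $H$ be an $L$-space with basis $h_1,\ldots,h_p$ and coordinate functions $a_1,\ldots,a_p$. The Leibniz rule gives
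\begin{equation}\label{eq:coordinates}
X\bigl(a_i(h)\bigr)=a_i(Xh)-\sum_ka_k(h)\,a_i(Xh_k)\qquad(X\in L,\ h\in H).
\end{equation}
We will use the following consequence to recognize elements of $F_\rho(Q)$.

\begin{lemma}\label{lem:recognition}
Let $N\subseteq H$ be an $L$-stable subset containing $h_1,\ldots,h_p$. If the elements $\db\,a_i(h)$, for $h\in N$ and $1\le i\le p$, span a finite-dimensional subspace of $\Om$, then all the $a_i(h)$ belong to $F_\rho(Q)$.
\end{lemma}

\begin{proof}
Applying $\db$ to~\eqref{eq:coordinates} shows that this subspace is $L$-stable. By~\eqref{eq:uniform}, it is zero.
\end{proof}

\section{Admissible ideals and the upper bound}\label{sec:upper}

\xc{Admissible ideals.}
Let $Q$ be an $L$-field, fix $\rho\ge1$, and put $F:=F_\rho(Q)$. The space $\fg:=F\otimes_\K L$ is a Lie algebra under
$$
[aX,bY]:=ab[X,Y]+aX(b)Y-bY(a)X,
$$
and it acts on every $L$-space over an $L$-field containing $F$. An {\em admissible ideal} is an $F$-subspace $\fn\subseteq\fg$ such that
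$$
\dim_F(\fg/\fn)<\infty,\qquad [L,\fn]\subseteq\fn,\qquad\text{and}\qquad\fn(F)=0.
$$
Such a subspace is an ideal of $\fg$, and it acts $F$-linearly. The kernel of $\fg\to\Der_\K(F)$ is admissible, and so is any finite intersection of admissible ideals.

For an $L$-space $E$, write $E[\fn^j]$ for the set of vectors killed by all products of $j$ elements of $\fn$. It is an $F$-subspace, and the identity $ZX=XZ-[X,Z]$ shows by induction on $j$ that it is $L$-stable. A vector is {\em thin}, or {\em $\rho$-thin} if $\rho$ needs to be specified, if it belongs to $E[\fn^j]$ for some admissible $\fn$ and some $j$. The quotients $E[\fn^j]/E[\fn^{j-1}]$ are $L$-spaces of finite rank over $F$, because $\fg$ acts on them and on $F$ through $\fg/\fn$.

\xc{Counting differential monomials.}
Let $\partial_1,\ldots,\partial_n$ be commuting $\K$-derivations of a field, and let $y_1,\ldots,y_l$ be elements of that field. The {\em weight} of a product $\prod_j\partial^{\alpha_j}y_{i_j}$ is $\sum_j(1+|\alpha_j|)$. The proof below uses the classical division of derivatives into principal and parametric ones, and keeps track of weights.

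\begin{lemma}\label{lem:monomials}
Suppose that the $\partial^\alpha y_i$ with $|\alpha|\le t$ generate a field of transcendence degree $O(t^{\rho-1})$ over $\K$. Then the dimension of the $\K$-span of the products of weight at most $t$ is $\rho$-small.
\end{lemma}

\begin{proof}
We distinguish the formal symbol $v=\partial^\alpha y_i$ from its value. Put $\ell(v):=\mu_i+\sum_j\lambda_j\alpha_j$, where the $\mu_i$ and $\lambda_j$ are positive reals that are linearly independent over $\mathbb Q$. Then $\ell$ is injective, and only finitely many symbols lie below any bound. Call $v$ {\em principal} if its value is algebraic over the field generated by the values of the symbols with smaller $\ell$, and {\em parametric} otherwise. The parametric symbols have algebraically independent values, so $O(t^{\rho-1})$ of them satisfy $\ell\le t$.

By Dickson's lemma, there are finitely many principal symbols $v_k$ such that every principal symbol is a derivative of one of them. For each $k$, choose a polynomial $P_k$ over $\K$, in $v_k$ and symbols with smaller $\ell$, that vanishes at their values while the value $S_k$ of $\partial P_k/\partial v_k$ is nonzero. Let $D\ge1$ bound the degrees of the $P_k$, and choose $\nu$ with $\nu\ge1+\ell(v_k)$ for all $k$. Choose $\varepsilon>0$ smaller than each of the following numbers: $1$; the $\lambda_j$; the differences $\ell(v_k)-\ell(z)$, for $z\ne v_k$ occurring in $P_k$; and all positive values of $\ell-\nu$. Put
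$$
x(v):=\max\{\ell(v)-\nu,0\}\qquad\text{and}\qquad w(v):=1+D\,x(v)/\varepsilon.
$$
Take as {\em generators} the $S_k^{-1}$, with degree $1$, and the values of the symbols $v$ that are parametric or satisfy $\ell(v)\le\nu$, with degree $w(v)$.

We claim that the value of every symbol $v$ is a polynomial of degree at most $w(v)$ in the generators. We argue by induction on $\ell(v)$. It suffices to treat a principal symbol $v=\partial^\beta v_k$ with $\ell(v)>\nu$, so that $\beta\neq0$. Applying $\partial^\beta$ to the relation $P_k$ expresses $S_kv$ as a linear combination of products $\prod_j\partial^{\beta_j}z_j$ with at most $D$ factors, where the $z_j$ occur in $P_k$, $\sum_j\beta_j=\beta$, and no pair $(\beta_j,z_j)$ equals $(\beta,v_k)$. Each factor satisfies $\ell\le\ell(v)-\varepsilon$. Moreover,
$$
\sum_jx(\partial^{\beta_j}z_j)\le x(v)-\varepsilon.
$$
If at most one term on the left is positive, this follows from the choice of $\varepsilon$. If at least two are positive, their sum is at most $\sum_j\lambda_j\beta^{(j)}+2(\ell(v_k)-\nu)\le x(v)-1$, where the $\beta^{(j)}$ are the entries of $\beta$. By induction, the value of $v$ has degree at most $1+D+D(x(v)-\varepsilon)/\varepsilon=w(v)$. This proves the claim.

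It remains to count the monomials of degree $O(t)$ in the generators. Put $r:=\rho-1$. If $r=0$, there are finitely many generators, and the count is polynomial. If $r\ge1$, then for every $z>0$ at most $Cz^r$ generators have degree at most $z$. Integration by parts gives $\sum_ge^{-y\deg g}\le C\,r!\,y^{-r}$ for $y>0$, where $g$ runs over the generators. The number of monomials of degree at most $t$ is therefore at most
$$
e^{yt}\prod_g\bigl(1-e^{-y\deg g}\bigr)^{-1}\le\exp\Bigl(yt+C\,r!\,y^{-r}\sum_{j\ge1}j^{-r-1}\Bigr).
$$
Taking $y=t^{-1/(r+1)}$ completes the proof.
\end{proof}

\begin{proposition}[Upper bound]\label{prop:upper}
Let $0=M_0\subseteq\cdots\subseteq M_c=M$ be $L$-modules. Suppose that each $M_j/M_{j-1}$ embeds in an $L$-space of finite rank over an $L$-field $F_j'$ with $F_\rho(F_j')=F_j'$. Then $\dim_\K U_te$ is $\rho$-small for every $e\in M$. In particular, this holds for every $\rho$-thin vector $e$.
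\end{proposition}

\begin{proof}
First let $H$ be an $L$-space of finite rank over a field $F'$ with $F_\rho(F')=F'$. We show that the image of $U_t$ in $\End_\K(H)$ has $\rho$-small dimension. Choose a basis $Y_1,\ldots,Y_p$ of $\fD(H)$ such that $Y_1,\ldots,Y_n$ induce commuting derivations $\partial_1,\ldots,\partial_n$ of $F'$ and the other $Y_i$ kill $F'$. Let $y_1,\ldots,y_l$ be the coordinates of the $s_j$ and of the $[Y_i,Y_k]$ in this basis. Give each $Y_i$ weight one. Moving a coefficient to the left by the Leibniz rule, or reordering two of the $Y_i$, does not increase the weight. Hence the image of $U_t$ lies in the span of the operators
$$
\mu\,Y_1^{k_1}\cdots Y_p^{k_p},\qquad k_1+\cdots+k_p\le t,
$$
where $\mu$ is a product of weight at most $2t$ of derivatives of the $y_i$. Each $\partial_i$ is an $F'$-linear combination of elements of $L$, so the derivatives of order at most $t$ of the $y_i$ lie in $\K(U_{Ct}S)$, for a constant $C$ and a finite set $S\subseteq F'$. Lemma~\ref{lem:monomials} therefore applies and gives the assertion.

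Now assume that $M\ne0$, and let $I\subseteq U$ be the annihilator of $\bigoplus_jM_j/M_{j-1}$. Then $I^cM=0$. Choose increasing subspaces $\Sigma_t\subseteq U_t$ complementary to $I\cap U_t$, and put $G_t:=I\cap\Sigma_tU_1$. By the first paragraph, $\dim\Sigma_t$ and $\dim G_t$ are $\rho$-small. For $j<t$ we have $\Sigma_jU_1\subseteq\Sigma_{j+1}+G_t$, and induction on $j$ gives $U_j\subseteq\Sigma_j+G_tU_j$ for $j\le t$. Iterating the case $j=t$, we obtain
$$
U_t\subseteq\Sigma_t+G_t\Sigma_t+\cdots+G_t^{c-1}\Sigma_t+I^c.
$$
Thus $\dim U_te$ is $\rho$-small. For the last assertion, take $M_j:=E[\fn^j]$.
\end{proof}

\section{Proof of the growth theorems}\label{sec:mainproof}

In this section and the next, $Q$ is an algebraically closed $L$-field, $\rho\ge1$, and $F:=F_\rho(Q)$. By Lemma~\ref{lem:differentials}, $F$ is algebraically closed. Call a vector $e$ {\em large} if there is $c>0$ such that
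$$
\dim_FFU_te\ge\exp\bigl(c\,t^{\rho/(\rho+1)}\bigr)\qquad\text{for all large }t.
$$
The same lower bound then holds for $\dim_\K U_te$. A vector $e$ is large as soon as $FUe$ contains a large vector, or $e$ has a large image under an $F$-linear homomorphism of $L$-modules. Our source of large vectors is the following statement, proved in Section~\ref{sec:expansion}.

\begin{proposition}[Expansion]\label{prop:expansion}
Let $E$ be an $L$-space of finite rank over $Q$, and let $e\in E$ be nonzero. If no nonzero element of $FUe$ is killed by an admissible ideal, then $e$ is large.
\end{proposition}

One would like to apply this to the quotient of $E$ by its thin vectors. These do not form a $Q$-subspace, however, and so the quotient is not an $L$-space over $Q$. We will cut it into two pieces, each of which lies in an $L$-space of finite rank over a suitable field.

\begin{lemma}[Finiteness over the constants]\label{lem:constants}
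Let $\fn$ be an admissible ideal, let $Q_0\subseteq Q$ be its field of constants, and let $H$ be a finite-dimensional $L$-space over $Q$. Then $\dim_{Q_0}H[\fn^j]<\infty$ for every $j$.
\end{lemma}

\begin{proof}
Consider a shortest $Q$-linear relation among given vectors of $H[\fn]$, with one coefficient equal to $1$. Applying $\fn$ shows that all its coefficients lie in $Q_0$. Hence $\dim_{Q_0}H[\fn]\le\dim_QH$. Choose $Z_1,\ldots,Z_k\in\fn$ with the same $Q$-linear span as $\fn$ in $\fD(H)$. The $Q_0$-linear map $h\mapsto(Z_1h,\ldots,Z_kh)$ sends $H[\fn^{j+1}]$ to $H[\fn^j]^k$ with kernel $H[\fn]$, and the lemma follows by induction.
\end{proof}

\begin{theorem}[Dichotomy]\label{thm:dichotomy}
Let $E$ be a finite-dimensional $L$-space over $Q$. Then every vector of $E$ is thin or large.
\end{theorem}

\begin{proof}
Choose an admissible ideal $\fn_0$ whose $Q$-linear span $\Delta$ in $\fD(E)$ has minimal dimension. Every admissible ideal may be replaced by its intersection with $\fn_0$, so we consider only admissible ideals contained in $\fn_0$. They all span $\Delta$, and hence have the same field of constants $Q_0$. This field is algebraically closed and $L$-stable, and it contains $F$; thus $F_\rho(Q_0)=F$.

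Let $T\subseteq E$ be the set of thin vectors. It is a $Q_0$-submodule, and each finitely generated $Q_0$-submodule of $T$ is killed by a power of a single admissible ideal. Put
$$
\Delta_1:=\{Y\in\Delta:Y(T)=0\}\qquad\text{and}\qquad H:=\Hom_Q(\Delta_1,E).
$$
These are finite-dimensional $L$-spaces over $Q$. The map
$$
\delta:E\longrightarrow H,\qquad\delta(e)(Y):=Ye,
$$
is $Q_0$-linear and $L$-equivariant. Its kernel $E_1$ is a $Q_0$-submodule containing $T$.

\xc{Step 1: $E_1$ has finite rank over $Q_0$.}
Choose $y_1,\ldots,y_k\in T$ such that every $Y\in\Delta$ killing all the $y_i$ lies in $\Delta_1$. Choose $\fn$ and $j$ with $y_1,\ldots,y_k\in E[\fn^j]$. On the $Q_0$-linear span of $\fn$ in $\Delta$, the map $Y\mapsto(Yy_i)_i$ takes values in $E[\fn^j]^k$, which is finite-dimensional over $Q_0$ by Lemma~\ref{lem:constants}. Its kernel lies in $\Delta_1$, and so acts as zero on $E_1$ and on $Q_0$. Since $\fn$ has finite codimension in $\fg$, the assertion follows.

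\xc{Step 2: if $g\in E_1$ and $\fn g\subseteq T$ for an admissible $\fn$, then $g\in T$.}
Put $N:=Q_0Ug$. The vectors of $E_1/T$ killed by $\fn$ form a $Q_0$-submodule, so $\fn N\subseteq N\cap T$. By Step~1 and Lemma~\ref{lem:dimension}(1), the $Q_0$-submodule $N\cap T$ is finitely generated. It is therefore killed by a power of an admissible ideal $\fn'$, and $g$ is killed by a power of $\fn\cap\fn'$.

\xc{Step 3: conclusion.}
Let $e\in E\setminus T$, and put $M:=FUe$. Suppose first that there is $g\in M\cap E_1$ with $g\notin T$. By Steps~1 and~2, Proposition~\ref{prop:expansion} applies, over the field $Q_0$, to the class of $g$ in $E_1/T$. Hence $e$ is large.

Suppose now that $M\cap E_1\subseteq T$, so that $\delta(e)\neq0$. By Proposition~\ref{prop:expansion}, applied to $H$ over $Q$, it suffices to show that no nonzero element of $\delta(M)$ is killed by an admissible ideal. Let $g\in M$ satisfy $\fn\,\delta(g)=0$, and put $N:=Q_0Ug$ and $N_1:=N\cap E_1$. Then $\delta(N)\subseteq H[\fn]$. It follows that $\fn Ug\subseteq M\cap E_1\subseteq T$, and hence $\fn N\subseteq N\cap T$. By Step~2, $N_1\subseteq T$.

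By Lemma~\ref{lem:constants}, $N_1$ has finite codimension in $N$ over $Q_0$. This implies that $N_1$ is finitely generated. Indeed, let $b_1,\ldots,b_k$ be a basis of a complement $N'$ of $N_1$ in $N$. Let $N''\subseteq N_1$ be the $Q_0$-submodule generated by the components in $N_1$ of $g$ and of the $s_jb_i$. Then $N'\oplus N''$ is $L$-stable and contains $g$, so it equals $N$, and $N''=N_1$. Thus $N_1$ is killed by a power of an admissible ideal. Since $\fn g\subseteq N_1$, the vector $g$ is thin, and $\delta(g)=0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modules}]
After extending scalars, we may assume that the $L$-field $Q$ is algebraically closed. For $\rho=n+1$ we have $F=Q$ by Lemma~\ref{lem:differentials}. The kernel of $\fg\to\fD(E)$ is then admissible, and every vector is thin. Let $r\ge0$ be the least integer such that every vector of $M_0$ is $(r+1)$-thin; thus $r\le n$. By Proposition~\ref{prop:upper}, $\dim U_tM_0$ is bounded by a polynomial if $r=0$, and by $\exp(Ct^{r/(r+1)})$ if $r\ge1$. In the latter case some vector of $M_0$ is not $r$-thin, and Theorem~\ref{thm:dichotomy}, with $\rho=r$, gives the matching lower bound.
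\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:modules} to $E:=QL$, with the adjoint action, and to $M_0:=L_1$. Then $U_tM_0=L_{t+1}$.
\end{proof}

\section{Expansion by an admissible ideal}\label{sec:expansion}

It remains to prove Proposition~\ref{prop:expansion}. We begin with a statement of commutative algebra, and then show that an admissible ideal of minimal span satisfies its hypothesis.

\xc{Products of subspaces.}
We use Pl\"unnecke's inequality in the following form (see~\cite{Petridis}): if $S$ and $B$ are finite nonempty subsets of an abelian group and $|S+B|\le\kappa|S|$, then the $h$-fold sumset of $B$ satisfies $|hB|\le\kappa^h|S|$ for every $h\ge1$.

Let $E$ be a $Q$-vector space and let $q\ge1$. For $F$-subspaces $\mathcal A\subseteq Q^q$ and $V\subseteq E^q$, write $\mathcal A\cdot V$ for the $F$-span of the vectors $a\cdot v:=\sum_ia_iv_i$ with $a\in\mathcal A$ and $v\in V$.

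\begin{lemma}[Doubling]\label{lem:doubling}
Let $\mathcal A\subseteq Q^q$ and $0\ne V\subseteq E^q$ be finite-dimensional $F$-subspaces. Suppose that there are $D_1,\ldots,D_k\in\Der_F(Q)$ such that the vectors $(a,D_1a,\ldots,D_ka)$, for $a\in\mathcal A$, span $(Q^q)^{k+1}$ over $Q$. If $\dim_FV<2^{\lfloor k/4q\rfloor}$, then $\dim_F\mathcal A\cdot V>2\dim_FV$.
\end{lemma}

\begin{proof}
We may assume that $E=Q^p$. Choose a smooth finitely generated $F$-subalgebra $R\subseteq Q$ containing all coordinates of the elements of $\mathcal A$ and $V$. Consider the variety of tuples $(z,\tau_1,\ldots,\tau_k)$, where $z\in\Spec R$ and the $\tau_j$ are tangent vectors at $z$. The condition that the vectors $(a(z),\tau_1a,\ldots,\tau_ka)$, for $a\in\mathcal A$, have full rank $q(k+1)$ is open. By hypothesis it holds at a $Q$-point. As $F$ is algebraically closed, it holds at an $F$-point.

At this point the $\tau_j$ are linearly independent. Extend them to a basis of the tangent space, and take dual local parameters $u_1,\ldots,u_N$. This gives an embedding $R\subseteq F[[u_1,\ldots,u_N]]$. Assign to the $u_j$ real weights that are linearly independent over $\mathbb Q$, lying in $(1,\frac32)$ for $j\le k$ and in $(\frac32,2)$ for $j>k$. Let $\epsilon_1,\ldots,\epsilon_q$ be the standard basis of $Q^q$. By the choice of the point, for all $i\le q$ and $j\le k$ the space $\mathcal A$ contains an element
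$$
a^{ij}=u_j\epsilon_i+(\text{terms of weight greater than }\tfrac32).
$$

A nonzero $v\in V$ has a term $u^\alpha(c_1,\ldots,c_q)$ of least weight, with $c_i\in F^p$. Define the {\em leading position} of $v$ to be $(\alpha,i,l)$, where $c_i$ is the first nonzero component and $l$ indexes its first nonzero entry. By Gaussian elimination, $V$ has exactly $\dim_FV$ leading positions. Hence, for some $i$, the set $S\subseteq\mathbb Z^{N+1}$ of pairs $(\alpha,l)$ such that $(\alpha,i,l)$ is a leading position satisfies
$$
\dim_FV/q\le|S|\le\dim_FV.
$$
If $v$ has leading position $(\alpha,i,l)$, then the term of least weight of $a^{ij}\cdot v$ is $u_ju^\alpha c_i$. Therefore $\dim_F\mathcal A\cdot V\ge|S+B|$, where $B$ consists of the first $k$ standard basis vectors of $\mathbb Z^{N+1}$.

Suppose that $\dim_F\mathcal A\cdot V\le2\dim_FV$. Then $|S+B|\le2q|S|$. Put $h:=\lfloor k/4q\rfloor$, which is positive since $V\ne0$. Pl\"unnecke's inequality gives
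$$
(2q)^h|S|\ge|hB|\ge\binom kh\ge(k/h)^h\ge(4q)^h.
$$
Thus $\dim_FV\ge2^h$, contrary to the assumption.
\end{proof}

\xc{An admissible ideal of minimal span.}
Let $E$ be an $L$-space of finite rank over $Q$. Choose an admissible ideal $\fn$ whose $Q$-linear span $\Delta$ in $\fD(E)$ has minimal dimension $q$, and assume that $q\ge1$. Write $\overline Z\in\Delta$ for the image of $Z\in\fn$. Let $\fh$ be the kernel of the natural map of $L$-spaces $Q\otimes_F\fn\to\Delta$, and define
$$
\beta:\fh\longrightarrow\Om\otimes_Q\Delta,\qquad\sum_lc_l\otimes Z_l\longmapsto\sum_l\db c_l\otimes\overline Z_l.
$$
The map $\beta$ is well defined because $\db$ is $F$-linear. It is $Q$-linear because $\sum_lc_l\overline Z_l=0$ on $\fh$, and it is $L$-equivariant because $\db$ is. Thus $W:=\beta(\fh)$ is a $Q$-submodule. Put
$$
\fn_t:=\fn\cap(F\otimes L_t)\qquad\text{and}\qquad W_t:=\beta\bigl(\fh\cap(Q\otimes_F\fn_t)\bigr).
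$$
The $W_t$ are finite-dimensional, they increase with union $W$, and $s_jW_t\subseteq W_{t+1}$. For $w\in W$ and $\xi\in\Delta^*$, let $\langle w,\xi\rangle\in\Om$ be the contraction. It satisfies
\begin{equation}\label{eq:contraction}
X\langle w,\xi\rangle=\langle Xw,\xi\rangle+\langle w,X\xi\rangle\qquad(X\in L).
\end{equation}
If $\eta=\sum_lc_l\otimes Z_l\in\fh$, then applying $\db$ to the relation $\sum_lc_l\,\xi(\overline Z_l)=0$ gives
\begin{equation}\label{eq:beta}
\langle\beta(\eta),\xi\rangle=-\sum_lc_l\,\db\bigl(\xi(\overline Z_l)\bigr).
\end{equation}

\begin{lemma}[Many parameters in every direction]\label{lem:directions}
There is $c_1>0$ such that, for all large $t$, every nonzero $\xi\in\Delta^*$ satisfies $\dim_Q\langle W_t,\xi\rangle\ge c_1t^\rho$.
\end{lemma}

\begin{proof}
We first show that $\Xi_0:=\{\xi\in\Delta^*:\langle W,\xi\rangle=0\}$ is zero. By~\eqref{eq:contraction}, $\Xi_0$ is a $Q$-submodule, and so is its annihilator $\Delta'\subseteq\Delta$. Choose a basis of $\Delta/\Delta'$ in the image of $\fn$, with coordinate functions $a_1,\ldots,a_p\in\Xi_0$. By~\eqref{eq:beta}, the $Q$-linear map
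$$
Q\otimes_F\fn\longrightarrow\Om,\qquad c\otimes Z\longmapsto c\,\db\bigl(a_i(\overline Z)\bigr),
$$
vanishes on $\fh$, which has finite codimension. Its image is therefore finite-dimensional, and Lemma~\ref{lem:recognition} shows that $a_i(\overline Z)\in F$ for all $Z\in\fn$ and all $i$. Consequently $\{Z\in\fn:\overline Z\in\Delta'\}$ is the kernel of an $F$-linear map $\fn\to F^p$. It is $L$-stable, so it is an admissible ideal. By minimality $\Delta'=\Delta$, that is, $\Xi_0=0$.

Since $\Delta^*$ is finite-dimensional, there is $t_1$ such that $\langle W_{t_1},\xi\rangle\ne0$ for every nonzero $\xi$. Fix such a $\xi$ and a nonzero $\omega\in\langle W_{t_1},\xi\rangle$. The space $\Xi:=QU_q\xi$ is $L$-stable, because $\dim\Delta^*=q$. Two inductions on $j$, both using~\eqref{eq:contraction}, give
$$
QU_j\omega\subseteq\langle W_{t_1+j},\Xi\rangle\qquad\text{and}\qquad\langle W_{t-j},QU_j\xi\rangle\subseteq QU_j\langle W_t,\xi\rangle.
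$$
For $t\ge t_1+q$, it follows that
$$
QU_{t-t_1-q}\,\omega\subseteq\langle W_{t-q},\Xi\rangle\subseteq QU_q\langle W_t,\xi\rangle.
$$
By the Leibniz rule, the last space has dimension at most $\dim_\K U_q\cdot\dim_Q\langle W_t,\xi\rangle$. By~\eqref{eq:uniform}, the first has dimension at least $c_0(t-t_1-q)^\rho$ once $t\ge t_0+t_1+q$. None of these constants depends on $\xi$.
\end{proof}

Fix a basis $Y_1,\ldots,Y_q$ of $\Delta$. For $Z\in\fn$, let $a(Z)\in Q^q$ be the coordinate vector of $\overline Z$, and put $\mathcal A_t:=a(\fn_t)$.

\begin{lemma}\label{lem:jets}
Suppose that $\fn_t$ spans $\Delta$ and that $\dim_Q\langle W_t,\xi\rangle\ge kq$ for every nonzero $\xi\in\Delta^*$. Then there are $D_1,\ldots,D_k\in\Der_F(Q)$ such that the vectors $(a,D_1a,\ldots,D_ka)$, for $a\in\mathcal A_t$, span $(Q^q)^{k+1}$.
\end{lemma}

\begin{proof}
Choose a finite-dimensional subspace $\Omega'\subseteq\Om$ with $W_t\subseteq\Omega'\otimes\Delta$. A linear form $\varphi$ on $\Omega'$ induces a map $\varphi\otimes1:W_t\to\Delta$. We construct $\varphi_1,\ldots,\varphi_k$ such that the induced map $W_t\to\Delta^k$ is surjective.

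Suppose that $\varphi_1,\ldots,\varphi_j$ have been found, with $j<k$, and let $W'$ be the kernel of the surjection $W_t\to\Delta^j$. Then $\dim\langle W',\xi\rangle\ge(k-j)q\ge q$ for every nonzero $\xi$. Consider the closed set of pairs $([\xi],\varphi)\in\mathbb P(\Delta^*)\times(\Omega')^*$ such that $\varphi$ vanishes on $\langle W',\xi\rangle$. Its fibers over $\mathbb P(\Delta^*)\cong\mathbb P^{q-1}$ have codimension at least $q$, so its dimension is less than $\dim\Omega'$. As $Q$ is algebraically closed, some $\varphi_{j+1}$ lies outside its projection to $(\Omega')^*$. Then $\varphi_{j+1}\otimes1$ maps $W'$ onto $\Delta$, which completes the induction.

Extend the $\varphi_j$ to $\Om$, and put $D_j:=\varphi_j\circ\db$. Consider the $Q$-linear map
$$
Q\otimes_F\fn_t\longrightarrow(Q^q)^{k+1},\qquad c\otimes Z\longmapsto c\,\bigl(a(Z),D_1a(Z),\ldots,D_ka(Z)\bigr).
$$
Its first component is surjective, with kernel $\fh\cap(Q\otimes_F\fn_t)$. By~\eqref{eq:beta}, the other components restrict on this kernel to the maps $-(\varphi_j\otimes1)\circ\beta$, which are jointly surjective. Hence the whole map is surjective.
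\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:expansion}]
Choose $\fn$ of minimal span as above. Since $\fn e\ne0$, we have $q\ge1$. For large $t$, Lemmas~\ref{lem:directions} and~\ref{lem:jets} show that $\mathcal A_t$ satisfies the hypothesis of Lemma~\ref{lem:doubling} with $k:=\lfloor c_1t^\rho/q\rfloor$. Put $h=h(t):=\lfloor k/4q\rfloor$ and
$$
V_j:=FU_{jt}e\qquad(0\le j\le h).
$$
The map $\nabla:v\mapsto(Y_1v,\ldots,Y_qv)$ is $F$-linear, and by hypothesis it is injective on $FUe$. Since $Zv=a(Z)\cdot\nabla v$ for $Z\in\fn$, we have
$$
\mathcal A_t\cdot\nabla V_j=\fn_tV_j\subseteq V_{j+1}.
$$
If $\dim_FV_h<2^h$, then Lemma~\ref{lem:doubling} gives $\dim_FV_{j+1}>2\dim_FV_j$ for every $j<h$, which is impossible because $\dim_FV_0=1$. Therefore
$$
\dim_FFU_{t\,h(t)}\,e\ge2^{h(t)},\qquad\text{with }h(t)\asymp t^\rho.
$$
Given a large integer $t'$, take the largest $t$ with $t\,h(t)\le t'$. Then $h(t)\asymp(t')^{\rho/(\rho+1)}$, and so $e$ is large.
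\end{proof}

\section{Consequences and applications}\label{sec:consequences}

\subsection*{Polynomial growth}

The following lemma passes from the field $F_1(Q)$ to an affine algebra.

\begin{lemma}[Affine models]\label{lem:affine}
Let $F$ be an $L$-field with $F_1(F)=F$, let $H$ be an $L$-space over $F$ with basis $h_1,\ldots,h_p$, and let $N=US\subseteq H$ with $S$ finite. There is an $L$-stable finitely generated $\K$-subalgebra $R\subseteq F$ such that $\bigoplus_iRh_i$ is $L$-stable and contains $N$. Consequently $L$ acts by derivations on the polynomial ring $B:=R[h_1,\ldots,h_p]$, and the kernel of this action annihilates $N$.
\end{lemma}

\begin{proof}
Let $S'\subseteq F$ consist of the coordinates of the elements of $S$ and of the $s_jh_i$. The transcendence degree of $\K(U_tS')$ is bounded, so for some $t$ the field $F':=\K(U_{t+1}S')$ is algebraic over $\K(U_tS')$. Each $s_j$ maps the smaller field into $F'$, and therefore preserves $F'$. Choose a finite set $S''\supseteq S'$ of generators of the field $F'$, and a common denominator $b\in\K[S'']$ of the elements $s_j(a)$ with $a\in S''$. Then $R:=\K[S'',b^{-1}]$ has the required properties.
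\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gromov}]
The implication $(1)\Rightarrow(2)$ is clear, and $(3)\Rightarrow(1)$ is Proposition~\ref{prop:upper} with $\rho=1$. Assume~(2). Replace $Q$ by its algebraic closure, and take $\rho=1$ and $E:=QL$. No generator $s_j\in E$ is large, so by Theorem~\ref{thm:dichotomy} there are an admissible ideal $\fn$ and an integer $c$ with $L\subseteq E[\fn^c]$. Put $I_j:=L\cap E[\fn^j]$.

Apply Lemma~\ref{lem:affine} to $H:=\fg/\fn$, with $N$ the image of $L$. Then $N$ spans a finite-dimensional space over $\Frac(R)$. Hence $E[\fn^j]/E[\fn^{j-1}]$ has finite rank over $\Frac(R)$, and $I_j/I_{j-1}$ is algebraic. This proves~(3).

Let $J$ be the kernel of the action of $L$ on $B$. Since $J$ annihilates $N$, we have $[J,L]\subseteq L\cap\fn$, and this ideal is nilpotent because $L\subseteq E[\fn^c]$. In particular $J$ is solvable, so $J=0$ if $L$ has no nonzero abelian ideal. Conversely, a finitely generated Lie algebra of derivations of an affine algebra has polynomial growth, as noted in the introduction.
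\end{proof}

\subsection*{Computing the exponent}

By~\eqref{eq:coordinates}, the coefficient field $C(L)$ is $L$-stable. Moreover, $\bigoplus_iC(L)X_i$ is an $L$-space over $C(L)$ containing $L$.

\begin{proof}[Proof of Theorem~\ref{thm:primitive}]
Proposition~\ref{prop:upper}, applied to this $L$-space with $\rho=\tau(L)+1$, gives $r(L)\le\tau(L)$.

Assume that $L$ is primitive. Replace $Q$ by its algebraic closure, and take $\rho:=r(L)+1$ and $E:=QL$. By Theorem~\ref{thm:dichotomy}, $L\subseteq E[\fn^c]$ for some admissible $\fn$ and some $c$. The $Q$-linear span of $\fn$ in $\Der_\K(Q)$ is closed under brackets and normalized by $L$, so it is $0$ or $QL$. In the first case, the subspace $FL\subseteq E$ is a quotient of $\fg/\fn$. In the second case, the constants of $\fn$ are killed by $L$ and hence lie in $F$, so $\dim_FE[\fn^c]<\infty$ by Lemma~\ref{lem:constants}. In both cases $\dim_FFL<\infty$. Lemma~\ref{lem:recognition}, with $N:=L$, now gives $C(L)\subseteq F$, that is, $\tau(L)\le r(L)$.
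\end{proof}

\begin{example}\label{ex:all}
Let $1\le r\le n$, and let $f(x_1,\ldots,x_r)$ be an entire function whose partial derivatives are algebraically independent over $\C$. Such functions exist by Baire's theorem, since the linear dependence of a given finite set of differential monomials is a closed and nowhere dense condition. Let $L$ be generated by the vector fields
$$
\partial_i,\qquad x_i\partial_j\quad(1\le i,j\le n),\qquad\text{and}\qquad f\partial_1
$$
on $\C^n$. A subspace of $\overline QL$ normalized by $L$ is stable under the operators
$$
Y\longmapsto[x_i\partial_j,Y]-x_i[\partial_j,Y]=-Y(x_i)\,\partial_j,
$$
which are the matrix units up to sign. Hence $L$ is primitive. The field $C(L)$ is generated by the $x_i$ and the derivatives of $f$, so $\tau(L)=r$. By Theorem~\ref{thm:primitive}, $\log\gamma_L(t)\asymp t^{r/(r+1)}$.\hfill\qed
\end{example}

\subsection*{Locally finite generators}

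We use Gabber's theorem~\cite{Gabber}: if $\mathcal D$ is a filtered $\mathbb Q$-algebra whose associated graded ring is commutative and noetherian, and $I\subseteq\mathcal D$ is a left ideal, then the radical of $\operatorname{gr}I$ is closed under the Poisson bracket.

\begin{proof}[Proof of Theorem~\ref{thm:lf}]
Let $s$ be one of the given generators. A finite subset of $C(L)$ lies in the field generated by the coordinates of the elements of some finite-dimensional $\ad_s$-stable subspace of $L$ containing $X_1,\ldots,X_n$. This field is finitely generated, and it is $s$-stable by~\eqref{eq:coordinates}. Hence every element of $\Omega:=\Omega_{C(L)/\K}$ lies in a finite-dimensional $s$-stable subspace.

We use the notation of the proof of Lemma~\ref{lem:differentials}, for the $L$-field $C(L)$ and $\rho=1$. The space $\Omega^0$ is a module over the ring of differential operators $\mathcal D:=C(L)[\partial_1,\ldots,\partial_k]$, where the $\partial_i$ form a commuting basis of the span of $L$ in $\Der_\K C(L)$. Let $I$ be the annihilator of some $\omega\in\Omega^0$. By the first paragraph, $I$ contains a monic polynomial in each generator $s$, so the radical of $\operatorname{gr}I$ contains the symbols of the generators. By Gabber's theorem it contains the symbols of all elements of $L$, and hence those of the $\partial_i$. Thus $\mathcal D\omega$ is finite-dimensional.

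It follows that $P=\Omega^0$ and $\Om=0$, so $F_1(C(L))=C(L)$. Therefore $\tau(L)=0$, and $L$ has polynomial growth by Theorem~\ref{thm:primitive}. Finally, apply Lemma~\ref{lem:affine} to $H:=\bigoplus_iC(L)X_i$ and $N:=L$. We obtain $C(L)=\Frac(R)$, and the kernel of the action on $B$ is central in $L$.
\end{proof}

\subsection*{Abstract Lie algebras and varieties}

\begin{corollary}\label{cor:codim}
Let $L$ be a finitely generated Lie algebra with a subalgebra of finite codimension $n$ that contains no nonzero ideal of $L$. Then the conclusions of Theorems~\ref{thm:main} and~\ref{thm:gromov} hold for $L$. In particular, a finitely generated simple Lie algebra with a proper subalgebra of finite codimension either embeds in $\Der_\K(B)$ for an affine domain $B$, or grows at least like $\exp(c\sqrt t)$.
\end{corollary}

\begin{proof}
The realization theorem of Guillemin and Sternberg~\cite{GS,Blattner} provides a homomorphism $L\to\Der_\K\K[[x_1,\ldots,x_n]]$ whose kernel is the largest ideal contained in the given subalgebra. Hence $L$ is a Lie algebra of vector fields of rank at most $n$.
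\end{proof}

\begin{corollary}\label{cor:varieties}
Let $\mathfrak L$ be a Lie algebra of vector fields of rank $n$, not necessarily finitely generated. Every finitely generated free algebra of the variety generated by $\mathfrak L$ satisfies the conclusion of Theorem~\ref{thm:main}.
\end{corollary}

\begin{proof}
Let $\partial_1,\ldots,\partial_n$ be a commuting basis of $Q\mathfrak L$. Let $R$ be the ring of functions $\mathfrak L^m\to Q$ generated by the constant functions and the $\K$-linear ones. It is a domain because $\K$ is infinite, and the $\partial_i$ act on it through the values of the functions. Let $a_{ij}\in R$ send $(Z_1,\ldots,Z_m)$ to the $i$th coordinate of $Z_j$. A Lie polynomial vanishes on the derivations $\sum_ia_{ij}\partial_i$ of $R$ exactly when it is an identity of $\mathfrak L$. These $m$ derivations therefore generate the free algebra in question, and its rank is at most $n$.
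\end{proof}

\subsection*{Observation spaces of control systems}

\begin{corollary}[Growth of the observation space]\label{cor:control}
For an analytic system~\eqref{eq:system} on a connected manifold of dimension $n$, exactly one of the following holds:
\begin{enumerate}
\item $\dim\mathcal O_t$ is bounded;
\item $\dim\mathcal O_t$ is at least $t+1$ for every $t$, and is bounded by a polynomial;
\item $\log\dim\mathcal O_t\asymp t^{r/(r+1)}$ for an integer $1\le r\le n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $Q$ be the fraction field of the ring of analytic germs at a point, and put $L:=\Lie(f_0,\ldots,f_k)$. Apply Theorem~\ref{thm:modules} to $E:=Q$ and $M_0:=\mathcal O_0$. If $\mathcal O_{t+1}=\mathcal O_t$ for some $t$, then the sequence is constant from that point on. Otherwise it increases strictly, and $\dim\mathcal O_t\ge t+1$.
\end{proof}

\end{document}
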